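\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}

\title[Non-gradient facilitated exclusion]{Hydrodynamic limit for facilitated exclusion processes without the gradient condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider exclusion processes on a ring in which a particle can jump only if the site behind it is occupied, and then does so at a rate which is a positive local function of the configuration. Our one structural assumption is that a finite-range Gibbs measure is stationary on the ergodic component. The rates need not be gradient or reversible, and no attractiveness is used. We show that a diffusive hydrodynamic limit holds if and only if the stationary current vanishes at every density. The limit is then a Stefan problem. It is valid for all initial configurations and all densities in $[0,1]$, with an explicit error bound. The proof rests on correctors which are accurate enough to absorb a logarithmic loss in the entropy production, caused by the melting of the frozen phase.
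\end{abstract}

\maketitle

\section{Introduction}

A hydrodynamic equation should retain little of the particle system it comes from: its conservation laws, its stationary states and a transport coefficient (see \cite{KL}). Proofs, however, often depend on the exact jump rates. This is the case for the \emph{facilitated exclusion process} (FEP), in which a particle jumps to an empty neighboring site at rate one if its other neighbor is occupied.

The FEP goes back to \cite{RPV}. It freezes below density $\frac12$ and stays active above. Blondel, Erignoux, Sasada and Simon \cite{BESS} proved that, starting from a product measure with a smooth profile larger than $\frac12$, its density solves $\partial_t\rho=\partial_u^2((2\rho-1)/\rho)$. Blondel, Erignoux and Simon \cite{BES} adapted a method of Funaki \cite{Fu} to reach general profiles, for which the limit is a Stefan problem. Erignoux, Simon and Zhao \cite{ESZ} gave another proof and treated the asymmetric process. These works rely on two special features of the rates: the current is the discrete gradient of a local function, and the gaps between empty sites form an attractive zero-range process. An arbitrarily small change of the rates can destroy both.

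Our main result is that the Stefan limit depends on neither. It holds for every choice of local rates with a finite-range Gibbs stationary state, provided this state carries no current. The proviso is necessary.

\medskip

For non-degenerate systems, the gradient condition was removed by Varadhan \cite{Va}. His method was applied to exclusion processes in \cite{FUY} for Bernoulli measures and in \cite{VY} for mixing Gibbs measures. Xu \cite{Xu} and Komoriya \cite{Ko} extended it to non-reversible processes of mean zero by decomposing the generator into cycles, an idea which we also use. Building on \cite{GGM}, Funaki, Gu and Wang \cite{FGW} obtained quantitative correctors and a polynomial rate of convergence for non-degenerate rates reversible under Bernoulli measures. None of these systems has transient states, and we meet two further obstacles.

The first is the frozen phase. Each time a particle fills a pair of adjacent empty sites, it makes a jump which cannot be undone and which may produce an entropy of order $\log N$. As a result we only bound the Dirichlet form by $(\log N)/N$, whereas Varadhan's method needs $1/N$. One should not expect better, since the Fisher information of a profile vanishing linearly at a front diverges logarithmically.

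The second obstacle follows from the first: we need correctors with an error $o((\log N)^{-1/2})$, for a non-product measure with hard constraints whose correlation length diverges at density $\frac12$. We show that Varadhan's construction, run between two finite scales, captures a fixed fraction of any local form, uniformly in the density. We then iterate. The proof is concluded by following an $H^{-1}$ norm, as in \cite{FS}, so that no two-blocks estimate is needed.

\medskip

The paper is organized as follows. Section \ref{sec:model} defines the model and states the results. Section \ref{sec:inv} describes the invariant measures and maps the ergodic component to an unconstrained lattice gas. Section \ref{sec:trans} bounds the time spent in locally transient configurations. Section \ref{sec:hydro} proves the theorems, given a Replacement Lemma. The correctors are built in Section \ref{sec:corr}, and the Replacement Lemma is proved in Section \ref{sec:repl}.

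\section{Model and results}\label{sec:model}

\subsection{Notations and conventions}
\begin{itemize}
\item We set $\T_N=\Z/N\Z$, $\T=\mathbb R/\Z$, $B_n(x)=\{x-n,\dots,x+n\}$ and $B_n=B_n(0)$. The \emph{bond} $b$ is the pair $\{b,b+1\}$.
\item Configurations are written $\eta\in\{0,1\}^{\T_N}$ or $\xi\in\{0,1\}^\Z$. A \emph{hole} is an empty site, and a \emph{defect} is a pair of adjacent holes. We denote by $\cE$ the set of $\xi$ without defects.
\item For a local function $G$ we write $G_x(\xi)=\tau_xG(\xi)=G(\xi_{x+\cdot})$. We say that $G$ has \emph{range} $R$ if it depends only on the sites of $B_R$. The sites of $I$ generate the $\sigma$-field $\cF_I$.
\item A function on $\T_N$ is identified with a step function on $\T$, constant on each $[\frac xN,\frac{x+1}N)$. We use the seminorm $\|v\|_{-1}^2=\sum_{k\ne0}(2\pi k)^{-2}|\hat v(k)|^2$.
\item Constants $C$ depend only on the model and on the time horizon $T$. We write $X\asymp Y$ if $X/C\le Y\le CX$. For $0<\eps\le\frac18$ we set $I_\eps=[\frac12+\eps,1-\eps]$.
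\end{itemize}

\subsection{The microscopic dynamics}
Let $c\ge0$ be a local function, and let $\eta(t)$ be the Markov process generated by $N^2\cL_N$, where
\[\cL_NG(\eta)=\sum_{b\in\T_N}c_b(\eta)\big(G(\eta^{b,b+1})-G(\eta)\big)\]
and $\eta^{b,b+1}$ is $\eta$ with the values at $b$ and $b+1$ exchanged. We always assume the following.
\begin{enumerate}
\item[(H1)] \emph{Facilitation.} We have $c(\xi)>0$ if and only if $c^{\rm FEP}(\xi)=1$, where
\[c^{\rm FEP}(\xi)=\xi_{-1}\xi_0(1-\xi_1)+(1-\xi_0)\xi_1\xi_2.\]
\item[(H2)] \emph{Gibbs stationary state.} There is a local function $U$ such that, with $H=\sum_xU_x$, the restriction of $e^{-H}$ to configurations without defects is invariant for $\cL_N$ for all large $N$.
\end{enumerate}
We normalize $U$ to vanish on the full configuration, and let $r\ge2$ be such that $U$ depends on at most $r$ consecutive sites.

For $\lambda\in\mathbb R$, consider the transfer matrix of $H-\lambda\sum\xi_x$ on words of length $r$ without defects. It is primitive. Let $e^{p(\lambda)}$ be its Perron root. The associated stationary Markov measure on $\cE$ gives to a word $w$ without defects, with $n\ge r$ sites and $k$ particles, the probability
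\begin{equation}\label{eq:cyl}
\mathsf l(w_1\cdots w_r)\;e^{-H(w)+\lambda k-p(\lambda)n}\;\mathsf r(w_{n-r+1}\cdots w_n),
\end{equation}
where $\mathsf l,\mathsf r$ are suitably normalized Perron vectors. Its density $\rho=p'(\lambda)$ increases from $\frac12$ to $1$ (see Lemma \ref{lem:gibbs}). We call this measure $\pi_\rho$, and define the compressibility and the stationary current by
\[\chi(\rho)=p''(\lambda),\qquad J(\rho)=\pi_\rho\big(c\,(\xi_0-\xi_1)\big).\]

\subsection{Main results}
Given a bounded measurable $\Phi$ on $[0,1]$, a \emph{weak solution} of
\begin{equation}\label{eq:pde}
\partial_t\rho=\partial_u^2\Phi(\rho)
\end{equation}
is a measurable $[0,1]$-valued function such that $\int\rho_tG=\int\rho_0G+\int_0^t\!\int\Phi(\rho_{t'})G''\,dt'$ for all $t$ and all smooth $G$ on $\T$. If $\Phi$ is continuous and non-decreasing, there is exactly one weak solution for each measurable $\rho_0:\T\to[0,1]$, by the theory of monotone operators in $H^{-1}$ \cite{Br}.

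Random configurations $\eta^N$ are \emph{associated with} a profile $\rho_0$ if $\frac1N\sum_xG(\frac xN)\eta^N_x\to\int G\rho_0$ in probability for every continuous $G$.

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
Assume {\rm(H1)}, {\rm(H2)} and $J\equiv0$. There is a continuous function $\Phi$ on $[0,1]$, with $\Phi(\rho)\asymp(2\rho-1)^+$ and with a continuous positive derivative on $(\frac12,1)$, such that the following holds. For all large $N$, every initial configuration $\eta(0)$, every weak solution $\rho$ of \eqref{eq:pde} and every $t\le T$,
\begin{equation}\label{eq:main}
\E\|\eta(t)-\rho_t\|_{-1}^2\le\|\eta(0)-\rho_0\|_{-1}^2+C\Big|\int_\T(\eta(0)-\rho_0)\Big|+Ce^{-\frac13(\log N)^{1/4}}.
\end{equation}
In particular, if $\eta(0)$ is associated with a measurable profile $\rho_0:\T\to[0,1]$, then $\eta(t)$ is associated with $\rho_t$ for every $t\ge0$.

The function $\Phi$ is given by the cell problem \eqref{eq:Phi}. If the measure in {\rm(H2)} is reversible, this is the Green--Kubo formula
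\begin{equation}\label{eq:GK}
\Phi'(\rho)=\frac1{2\chi(\rho)}\inf_{F\ \rm local}\pi_\rho\bigg[c(\xi)\Big(\xi_0-\xi_1+\sum_{x\in\Z}\big(F_x(\xi^{0,1})-F_x(\xi)\big)\Big)^2\bigg].
\end{equation}
\end{theorem}

\begin{theorem}[The current must vanish]\label{thm:conv}
Assume {\rm(H1)}, {\rm(H2)} and $J\not\equiv0$. There are initial laws associated with a profile $\rho_0$ such that, whatever the bounded function $\Phi$, no weak solution of \eqref{eq:pde} has the property that $\eta(t)$ is associated with $\rho_t$ for all $t\ge0$.
\end{theorem}

\begin{remark}
For $c=c^{\rm FEP}$ we have $U=0$ and $\Phi(\rho)=(2\rho-1)^+/\rho$, which gives the hydrodynamic limits of \cite{BESS,BES}. Theorem \ref{thm:main} applies to all rates satisfying {\rm(H1)} and detailed balance on $\cE$ for a finite-range Hamiltonian. An example is $c=(1+\theta\xi_{-2}\xi_3)c^{\rm FEP}$ with $\theta>0$. It is not gradient, because the total current of the periodic configuration $\cdots010111011\cdots$ is not zero. A non-reversible example with $U=0$ is $c=c^{\rm FEP}+\mathbf 1_{\{e_0e_3=1\}}+\mathbf 1_{\{e_{-3}e_0=-1\}}$, with $e$ as in \eqref{eq:gse}.
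\end{remark}

\begin{remark}
We do not expect the rate in \eqref{eq:main} to be optimal. Our results say nothing about rates whose stationary state is not a finite-range Gibbs measure.
\end{remark}

\section{Invariant measures and correspondence with a lattice gas}\label{sec:inv}

\subsection{A gradient reference dynamics}
The \emph{move} $T_b$ exchanges $\xi_b$ and $\xi_{b+1}$ if $\xi_{b-1}=\xi_{b+2}=1$, and does nothing otherwise. We set $\nabla_bG=G\circ T_b-G$. Moves leave the defects unchanged. The only other jumps of the process are $1100\to1010$ and its mirror image, and each destroys one defect.

Let $\hat\xi$ be obtained from $\xi$ by deleting site $0$ and closing the gap. After cancelling equal terms, $H(\xi)-H(\hat\xi)$ is a local function. We define
\begin{equation}\label{eq:gse}
\begin{gathered}
g=\xi_0\max(\xi_{-1},\xi_1)\,e^{H(\xi)-H(\hat\xi)},\qquad s=g_0(1-\xi_1)+g_1(1-\xi_0),\\
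e=\xi_{-1}\xi_2(\xi_0-\xi_1).
\end{gathered}
\end{equation}
Deleting either particle of $11$ gives the same word, and so does deleting the particle of $10$ or of $01$. Hence
\begin{equation}\label{eq:ref}
\begin{gathered}
g_b=g_{b+1}\ \text{ if }\xi_b=\xi_{b+1},\qquad s_b(\xi_b-\xi_{b+1})=g_b-g_{b+1},\\
e^{-H}s_b\ \text{ is invariant under }T_b.
\end{gathered}
\end{equation}
Thus the rates $s\asymp c$ are gradient, and reversible on $\cE$. For unconstrained one-dimensional Gibbs measures, the existence of such rates is due to Nagahata \cite{Na}.

A function $v$ is \emph{odd at $b$} if $v\circ T_b=-v$. For such $v$, and for $\pi$ any of the Gibbs measures used in this paper,
\begin{equation}\label{eq:ibp}
\tfrac12\pi(s_b\,v\,\nabla_bG)=-\pi(s_b\,v\,G),\qquad\text{and in particular }\pi(s_bv)=0.
\end{equation}

\subsection{Grand canonical measures}
Let $z(\rho)=\pi_\rho(g)$, extended by $z=0$ on $[0,\frac12]$ and $z(1)=1$.

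\begin{lemma}\label{lem:gibbs}
The map $p'$ is an increasing bijection onto $(\frac12,1)$. On this interval,
\[z=e^{\lambda-p},\qquad\tfrac12\pi_\rho(s)=(1-\rho)z=\chi z',\qquad z\asymp2\rho-1,\qquad|1-z|\le C(1-\rho).\]
Moreover, for $\rho\in I_\eps$ the following hold.
\begin{enumerate}
\item[(a)] A word $w$ of length $n$ without defects satisfies $\pi_\rho(w)\ge\eps^{Cn}$ and $|\partial_\rho\log\pi_\rho(w)|\le\eps^{-C}n$. Both $\chi$ and $z'$ lie in $[\eps^C,\eps^{-C}]$.
\item[(b)] If $G$ has range $R\ge1$, then
\[\pi_\rho\Big(\Big|\frac1n\sum_{x=1}^nG_x-\pi_\rho(G)\Big|>t\Big)\le2\exp\Big(-\frac{\eps^Cnt^2}{R^2\|G\|_\infty^2}\Big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\xi\mapsto\hat\xi$ is a bijection from $\cE\cap\{g>0\}$ onto $\cE$. By \eqref{eq:cyl}, $\pi_\rho(g\,G(\hat\xi))=e^{\lambda-p}\pi_\rho(G)$ for local $G$. This gives the formulas for $z$ and $\pi_\rho(s)$, and $dz/d\lambda=(1-\rho)z$. The two bounds on $z$ hold because $g\asymp\xi_{-1}\xi_0+\xi_0\xi_1$, $\pi_\rho(\xi_0\xi_1)=2\rho-1$, and $g=1$ when there is no hole near $0$.

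The alternating configuration shows that $p\ge\lambda/2-C$, so $2\rho-1\le Ce^{\lambda/2}$. Comparing the words $101$ and $111$ gives $1-\rho\le Ce^{-\lambda}$. This identifies the limits of $p'$, and shows that $|\lambda|\le C|\log\eps|$ when $\rho\in I_\eps$. The non-zero entries of the transfer matrix then lie in $[\eps^C,\eps^{-C}]$, and so do its Perron root and the ratios of the entries of its Perron vectors. The bound $\pi_\rho(w)\ge\eps^{Cn}$ follows.

In particular the chain, read in either direction, satisfies Doeblin's condition in a bounded number of steps with constant $\eps^C$. Hence $\chi\le\eps^{-C}$, and $\partial_\lambda\log\pi_\rho(w)=\sum_x(\pi_\rho(\xi_x|w)-\rho)$ is $O(n+\eps^{-C})$. Also the martingale increments of $\sum G_x$ are at most $\eps^{-C}R\|G\|_\infty$, so (b) is Azuma's inequality.

Finally, given the sites outside $r\Z$, those of $r\Z$ are independent. Each has variance at least $\eps^C$ if its two neighbors are occupied, which has probability at least $1-\rho$. Since $\chi$ is the variance of the particle number per site, $\chi\ge\eps^C$.
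\end{proof}

\subsection{Correspondence with an unconstrained lattice gas}\label{ssec:letters}
Let $\Lambda$ be the set of bonds inside an interval $[x_1,x_2]$. A \emph{$\Lambda$-class} is an orbit in $\cE$ of the moves $T_b$, $b\in\Lambda$, equipped with the probability proportional to $e^{-H}$. If $\xi_{x_1-1}=0$ then site $x_1$ never changes, and similarly on the right. After discarding such sites we may assume $\xi_{x_1-1}=\xi_{x_2+1}=1$.

The restriction of $\xi$ to $[x_1,x_2+1]$ is then a word in the \emph{letters} $\mathsf M=1$ and $\mathsf D=01$, and the moves are the exchanges of adjacent letters. So a class consists of all the elements of $\cE$ with a given exterior and a given number of particles. In terms of letters, $H$ is again translation invariant and of finite range, and there is no constraint.

We use the following theorem of Lu and Yau \cite{LY}; see also Cancrini and Martinelli \cite{CM}. \emph{For a translation invariant finite-range interaction on $\{\mathsf M,\mathsf D\}^\Z$, every canonical Gibbs measure on an interval of $n$ sites satisfies the Poincar\'e inequality for nearest-neighbor exchanges with constant $Cn^2$, uniformly in the boundary condition and in the number of $\mathsf M$'s.} These papers assume exponential mixing, uniformly in the chemical potentials. In one dimension this always holds: changing a boundary condition changes the measure by a factor bounded independently of the chemical potentials, so Doeblin's coupling applies. Therefore, on every $\Lambda$-class,
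\begin{equation}\label{eq:gap}
\operatorname{Var}(G)\le C|\Lambda|^2\sum_{b\in\Lambda}E\big[(\nabla_bG)^2\big].
\end{equation}

Let $\Pi_\Lambda$ denote averaging over $\Lambda$-classes and let $S_\Lambda=\sum_{b\in\Lambda}s_b\nabla_b$. We write $S_\Lambda^{-1}G$ for the solution of $S_\Lambda V=G-\Pi_\Lambda G$ with $\Pi_\Lambda V=0$. Each point of a class has mass at least $e^{-C|\Lambda|}$, so by \eqref{eq:gap} the mixing time is at most $C|\Lambda|^3$. Hence
\begin{equation}\label{eq:inv}
\|S_\Lambda^{-1}\|\le C|\Lambda|^3\quad\text{on }L^\infty\text{ and on every }L^2(\pi_\rho).
\end{equation}
All this applies on $\T_N$ when there is no defect near $\Lambda$.

\subsection{The odd part of the rates}
\begin{lemma}\label{lem:tele}
Let $G$ have range $R$ and vanish on the full configuration. Suppose that $\sum_xG_x=0$ on the elements of $\cE$ with finitely many holes. Then $G=q-\tau_1q$ on $\cE$, where $q$ has range $R$ and depends linearly on $G$.
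\end{lemma}

\begin{proof}
On these configurations set $q=\sum_{x\ge0}G_x=-\sum_{x<0}G_x$. Filling the holes to the left of $B_R$ does not change the first expression. Filling those to its right does not change the second. So $q$ has range $R$, and the identity extends to $\cE$ by locality.
\end{proof}

On $\cE$ write $c=s(a+\omega)$, where $a\circ T_0=a$, $\omega$ is odd at $0$, and $a\asymp1$. By \eqref{eq:ibp}, assumption (H2) says that $\sum_bs_b\omega_b=0$ on every large ring without defects. Lemma \ref{lem:tele} gives a local function $q$ with
\begin{equation}\label{eq:q}
s\,\omega=q-\tau_1q\quad\text{on }\cE.
\end{equation}
Since $e=\nabla_0\sum_{|x|\le n}x\xi_x$ for all $n\ge1$, \eqref{eq:ibp} also yields
\begin{equation}\label{eq:J}
J=\pi_\rho(s\omega e)=-2\sum_xx\operatorname{Cov}(q-\tau_1q,\xi_x)=2\sum_x\operatorname{Cov}(q,\xi_x)=2\,\partial_\lambda\pi_\rho(q).
\end{equation}
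From now on $r$ is so large that $c,g,s,a,\omega,q$ and $\tau_1q$ have range $r$.

\section{Transient configurations and Dirichlet estimates}\label{sec:trans}

Let $\nu$ be the probability proportional to $e^{-H}$ on all of $\{0,1\}^{\T_N}$, and let $f_t$ be the density of the law of $\eta(t)$ with respect to $\nu$. Set
\[\cD(f)=\sum_b\nu\big(s_b(\nabla_b\sqrt f)^2\big).\]
Let $\cM_n(\eta)$ be the number of sites $y$ such that $B_n(y)$ contains both words $00$ and $11$.

\begin{lemma}\label{lem:dir}
For every initial law and every $1\le n\le N/3$,
\[\int_0^T\cD(f_t)\,dt\le\frac{C\log N}N,\qquad\int_0^T\E\cM_n(\eta(t))\,dt\le\frac{Cn^3\log N}N.\]
\end{lemma}

\begin{proof}
By taking a closest pair of words $00$ and $11$, we see that each box counted by $\cM_n$ contains $1(10)^j0$ or its mirror image, for some $1\le j\le n$.

\textsc{Step 1 -- Bounded boxes.} From such a word, $j$ successive jumps destroy a defect. So if $y$ is counted by $\cM_{r+1}$ at time $t$, then with probability at least $1/C$ a defect of $B_{r+1}(y)$ is destroyed before time $t+N^{-2}$. At most $N$ defects are ever destroyed. Summing over $y$ and integrating over $t$ gives
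\begin{equation}\label{eq:M}
\int_0^\infty\E\cM_{r+1}(\eta(t))\,dt\le C/N.
\end{equation}

\textsc{Step 2 -- Entropy.} We have $0\le\nu(f_t\log f_t)\le CN$. For $t>0$, with $f=f_t$ and $f^b(\eta)=f(\eta^{b,b+1})$,
\[N^{-2}\partial_t\,\nu(f\log f)=\sum_b\nu\big(c_bf\log(f^b/f)\big).\]
Call $b$ \emph{clean} if $B_r(b)$ contains no defect. At most $\cM_{r+1}$ bonds have $c_b>0$ without being clean. For them we use $f\log(f^b/f)\le2f\log N+N^{-2}f^b$, so they contribute at most $C\log N\,\E\cM_{r+1}+C/N$. Their contribution to $\cD(f)$ is at most $C\,\E\cM_{r+1}$.

For clean bonds we use $f\log(f^b/f)\le f^b-f-(\sqrt{f^b}-\sqrt f)^2$. By \eqref{eq:ibp} and \eqref{eq:q}, the terms $f^b-f$ add up to
\[-2\,\nu\Big(f\sum_{b\ \rm clean}(q_b-q_{b+1})\Big).\]
The inner sum telescopes along each run of clean bonds. By \eqref{eq:q}, $q$ takes the same value on the two alternating configurations. At each end of a run, either the configuration alternates within distance $r$, or that end is counted by $\cM_{r+1}$. So the inner sum is $O(\cM_{r+1})$. Altogether,
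\[N^{-2}\partial_t\,\nu(f\log f)\le-\cD(f)/C+C\log N\,\E\cM_{r+1}+C/N.\]
With \eqref{eq:M}, this proves the first bound.

\textsc{Step 3 -- Large boxes.} Let $P_j^x$ be the event that the word $1(10)^j0$ starts at $x-1$. Set
\[h_j=\sum_x\nu(fs_x\mathbf 1_{P_j^x}),\qquad d_j=\sum_x\nu\big(s_x(\nabla_x\sqrt f)^2\mathbf 1_{P_j^x}\big).\]
For fixed $x$ these events are disjoint, so $\sum_jd_j\le\cD(f)$. For $j\ge2$ the move $T_x$ sends $P_j^x$ into $P_{j-1}^{x+2}$, and on the image $s_x=g_{x+1}=g_{x+2}=s_{x+2}$. By \eqref{eq:ref} and the triangle inequality, $\sqrt{h_j}\le\sqrt{h_{j-1}}+\sqrt{d_j}$. Hence $h_j\le2h_1+2j\cD(f)$, where $h_1\le C\,\E\cM_{r+1}$. The mirror words are treated likewise. Each word lies in at most $2n+1$ boxes, so $\E\cM_n\le Cn^3(\E\cM_{r+1}+\cD(f))$.
\end{proof}

In the rest of this section and in Sections \ref{sec:hydro} and \ref{sec:repl} we fix
\begin{equation}\label{eq:scales}
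\ell=\lfloor N^{3/5}\rfloor,\qquad\eps=e^{-(\log N)^{1/4}},\qquad\bar G_x=\frac1{2\ell+1}\sum_{y\in B_\ell(x)}G_y.
\end{equation}
We write $N^{o(1)}$ for any quantity bounded by $\exp(C(\log N)^{3/4})$.

Let $\mathcal G$ be a family of $N^{o(1)}$ functions with range and supremum norm $N^{o(1)}$, which contains $\xi_0$ and $g$. We classify the sites $y$ of a configuration $\eta$ as follows.
\begin{itemize}
\item $y$ is \emph{quiet} if $\bar\eta_x\ge1-\eps$ for all $x\in B_{2\ell}(y)$, or if for all these $x$ we have $\bar\eta_x\le\frac12+\eps$ and at most $4\eps\ell$ words $11$ in $B_\ell(x)$.
\item $y$ is \emph{typical} if $B_{5\ell}(y)$ contains no defect and there is $\varrho\in I_{\eps/8}$ such that $|\bar G_x-\pi_\varrho(G)|\le\ell^{-1/8}$ for all $G\in\mathcal G$ and $x\in B_{2\ell}(y)$.
\item $y$ is \emph{bad} if it is neither quiet nor typical.
\end{itemize}
By Lemma \ref{lem:gibbs},
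\begin{equation}\label{eq:good}
\bar s_y\le C\eps\ \text{ if $y$ is quiet},\qquad|\bar g_y-z(\bar\eta_y)|\le C\eps\ \text{ if $y$ is not bad}.
\end{equation}

\begin{lemma}[One-block estimate]\label{lem:one}
The expected fraction of bad sites, integrated over $[0,T]$, is at most $CN^{-1/5}\log N$.
\end{lemma}

\begin{proof}
If $B_{5\ell}(y)$ contains no $11$, then $y$ is quiet. Boxes containing both $00$ and $11$ contribute at most $C\ell^3N^{-2}\log N$ by Lemma \ref{lem:dir}. So suppose that $B_{5\ell}(y)$ has no defect. Let $n$ be the number of particles in $B_{4\ell}(y)$ and $\varrho=n/(8\ell+1)$. This box contains $(2\varrho-1)(8\ell+1)+O(1)$ words $11$, so $y$ is quiet unless $\varrho\in I_{\eps/8}$.

Assume $\varrho\in I_{\eps/8}$, and consider the class of $\eta$ for the bonds inside $B_{4\ell}(y)$. Let $P_k$ be the $\pi_\varrho$-probability of seeing $k$ particles in the box and the same values as in $\eta$ on the $r$ sites on either side of it. By Lemma \ref{lem:gibbs}, $\sum_kP_k\ge\eps^C$, and some $k$ with $|k-n|\le\eps^{-C}\sqrt\ell$ has $P_k\ge\eps^C/\ell$.

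In this range $P_{k\pm1}\ge\eps^C\ell^{-3}P_k$. Indeed, we can raise $k$ by filling a hole, and lower it by deleting two letters $\mathsf M$ and inserting a $\mathsf D$. These maps change $H$ by $O(1)$ and are at most $C\ell^3$-to-one. Thus $P_n\ge\exp(-N^{o(1)}\sqrt\ell)$. The law of the class is $\pi_\varrho$ conditioned on the event defining $P_n$. By Lemma \ref{lem:gibbs}(b) and a union bound, under this law $y$ is bad with probability at most $\exp(-\ell^{2/3})$.

On each class, $f\le2(\sqrt f-\Pi\sqrt f)^2+2\Pi f$, where $\Pi$ is the class average. By \eqref{eq:gap}, the remaining case therefore has probability at most
\[2\exp(-\ell^{2/3})+C\ell^2\sum_{b\in B_{4\ell}(y)}\nu\big(s_b(\nabla_b\sqrt{f_t})^2\big).\]
We average over $y$ and apply Lemma \ref{lem:dir}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:conv}: Hydrodynamic limit}\label{sec:hydro}

\subsection{The Replacement Lemma}
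Fix $\eta(0)$ and a weak solution $\rho$, and let $\mu=\int(\eta(0)-\rho_0)$. For $\eta$ with as many particles as $\eta(0)$, let $\psi=\psi(t,\eta)$ be the solution of $-\psi''=\bar\eta-\rho_t-\mu$ on $\T$ with mean zero. Let $\psi_x$ be its average over $[\frac xN,\frac{x+1}N)$, and set
\[Q(t,\eta)=\tfrac12\|\bar\eta-\rho_t\|_{-1}^2=\tfrac12\int(\psi')^2,\qquad\varphi_x=N(\psi_{x+1}-\psi_x).\]
The function $\psi''$ is bounded, and \eqref{eq:pde} gives $\partial_t\psi=\Phi(\rho_t)-\int\Phi(\rho_t)$. Since $\bar\varphi_x=N(\psi_{x+\ell+1}-\psi_{x-\ell})/(2\ell+1)$, we have for almost every $t$
\begin{equation}\label{eq:phi}
|\varphi_x|\le C,\quad|\varphi_{x+1}-\varphi_x|\le\frac CN,\quad|\partial_t\bar\varphi_x|\le\frac{CN}\ell,\quad\partial_tQ=-\int\psi''\,\Phi(\rho_t).
\end{equation}
An exchange at $b$ changes $\bar\eta$ only at $b-\ell$ and $b+\ell+1$, by $\pm1/(2\ell+1)$. It changes $\psi'$ by $O(1/(N\ell))$ between these points and by $O(N^{-2})$ elsewhere. Hence
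\begin{equation}\label{eq:jump}
\begin{gathered}
|\varphi_x(\eta^{b,b+1})-\varphi_x(\eta)|\le C/(N\ell),\\
N^2\big(Q(\eta^{b,b+1})-Q(\eta)\big)=\bar\varphi_b\,(\eta_b-\eta_{b+1})+O(1/\ell).
\end{gathered}
\end{equation}

\begin{lemma}[Replacement Lemma]\label{lem:RL}
Assume $J\equiv0$, and let $\Phi$ be given by \eqref{eq:Phi}. For each large $N$ there is a $C$-Lipschitz function $\Xi$ on $[0,\infty)$ such that $|\Xi\circ z-\Phi|\le C\eps$ and, for $t\le T$,
\[\bigg|\E\Big[Q(t,\eta(t))-Q(0,\eta(0))-\int_0^t\Big(\partial_tQ+\sum_x(\varphi_x-\varphi_{x-1})\,\Xi(\bar g_x)\Big)\Big]\bigg|\le C\sqrt{\eps\log N},\]
the integrand being evaluated along the process.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}
The properties of $\Phi$ are established in Section \ref{ssec:cell}. By Taylor's formula, $\varphi_x-\varphi_{x-1}=\int\psi''\beta_x$, where the quadratic splines $\beta_x\ge0$ form a partition of unity and $\beta_x$ is supported within distance $2/N$ of $x/N$. By \eqref{eq:phi}, the integrand in Lemma \ref{lem:RL} equals
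\[-\int_\T(\bar\eta-\rho_t-\mu)\Big(\sum_x\beta_x\,\Xi(\bar g_x)-\Phi(\rho_t)\Big).\]
We have $|\bar g_{x+1}-\bar g_x|\le C/\ell$. By \eqref{eq:good} and Lemma \ref{lem:one}, replacing the sum by $\Phi(\bar\eta)$ costs at most $C\eps$ after taking the expectation and integrating in time. Since $\Phi$ is non-decreasing, the resulting integral is at most $C|\mu|$. Finally $\|\bar\eta-\eta\|_{-1}\le C\ell/N$, and \eqref{eq:main} follows.

If $\eta(0)$ is associated with $\rho_0$, the Fourier coefficients of $\eta(0)-\rho_0$ are bounded and each tends to $0$ in probability. So the expectation of the right-hand side of \eqref{eq:main} tends to $0$. With conservation of mass, this gives the convergence at time $t$ for smooth test functions, and then for continuous ones.\qed

\subsection{Proof of Theorem \ref{thm:conv}}
Choose $\varrho$ with $J(\varrho)\ne0$; constants may now depend on $\varrho$. Let $\nu_\varrho$ be the probability proportional to $e^{-H+\lambda\sum\eta_x}$ on ring configurations without defects, where $p'(\lambda)=\varrho$. It is invariant by (H2), and comparable to $\pi_\varrho$ on its support by \eqref{eq:cyl}. Start from $\nu_\varrho$ conditioned on $[0,\delta N]$ being full. This law is associated with the profile equal to $1$ on $[0,\delta]$ and to $\varrho$ elsewhere. At all times, the law of the process has density at most $Ce^{C\delta N}$ with respect to $\nu_\varrho$.

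Let $j_x=c_x(\eta_x-\eta_{x+1})$. For $\delta$ small, Lemma \ref{lem:gibbs}(b) shows that $\frac1N\sum_x\E j_x$ stays within $|J(\varrho)|/2+o(1)$ of $J(\varrho)$ at all times. By conservation of mass, $\int_0^t\E(j_x-j_y)=O(1/N)$ for all $x,y$. So for each $t>0$ and large $N$, we have $|\int_0^t\E j_x|\ge t|J(\varrho)|/3$ for every $x$.

Now $|j_x|\le C(2-\eta_x-\eta_{x+1})$. Any limit profile must therefore satisfy
\[\frac1t\int_0^t\!\int_\T G\,(1-\rho_{t'})\,dt'\ge\frac1C\int_\T G\qquad\text{for all $t>0$ and all smooth }G\ge0.\]
For a weak solution and $G$ supported in $(0,\delta)$, the left-hand side tends to $0$ with $t$. This is a contradiction.\qed

\section{Correctors and the diffusion coefficient}\label{sec:corr}

In this section we assume $J\equiv0$ and work on $\cE$. The parameter $\eps\in(0,\frac18]$ is arbitrary, $\pi=\pi_\rho$, and $\|\cdot\|_2$ is the norm of $L^2(\pi)$. Constants depend on neither $\rho$ nor $\eps$.

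\subsection{Forms and cycles}
A \emph{flow} is a family $\Psi=(\Psi_b)$ in which $\Psi_b$ is odd at $b$. Its \emph{divergence} is $\sum_bs_b\Psi_b$. By \eqref{eq:ibp}, the divergence of a flow supported on $\Lambda$ has mean zero on $\Lambda$-classes. A \emph{cycle} is a finitely supported flow of local functions with zero divergence. It has range $R$ if it is supported on $B_R$ and each $\Psi_b$ has range $R$.

A \emph{form} is a local function $v$ which is odd at $0$. It defines the flow $v_b=\tau_bv$. We equip forms with the scalar product $\langle v,w\rangle=\frac12\pi(svw)$, whose norm satisfies $\|v\|\asymp\|v\|_2$. Examples of forms are $e$ and, for a local function $F$ and a cycle $\Psi$,
\[dF=\sum_x\nabla_0F_x=\sum_b\tau_{-b}\nabla_bF,\qquad[\Psi]=\sum_b\tau_{-b}\Psi_b.\]

These three types are mutually orthogonal. Indeed, on any finite set of bonds the flow of $\alpha e+dF$ equals $(\nabla_bY)$, where $Y=\sum_{|x|\le n}(\alpha x\xi_x+F_x)$ and $n$ is large. So \eqref{eq:ibp} gives $\langle\alpha e+dF,[\Psi]\rangle=-\pi(Y\sum_bs_b\Psi_b)=0$. By \eqref{eq:ref}, $\langle e,dF\rangle=-\pi((g_{-n}-g_{n+1})F)$ for all large $n$, and this tends to $0$.

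\begin{lemma}\label{lem:cycles}
There are cycles $\Theta^n$, $n\ge1$, supported on $B_n$ and of range $n+C$, such that $\|\Theta^n_b\|_\infty\le Ce^{-n/C}$ and $\omega=\sum_n[\Theta^n]$.
\end{lemma}

\begin{proof}
By \eqref{eq:J} we may normalize $q$ so that $\pi_\rho(q)=0$ for all $\rho$. Let $q^{(-1)}=q$ and $q^{(n)}=\Pi_{B_n}q$ for $n\ge0$. We claim that
\begin{equation}\label{eq:expo}
\|q^{(n)}\|_\infty\le Ce^{-n/C}.
\end{equation}
Fix a $B_n$-class, with first site $x_1$ as in Section \ref{ssec:letters}. It has $L\asymp n$ letters, say $k$ of them $\mathsf M$. By \eqref{eq:q}, $q_x-q_{x+1}$ has mean zero on the orbits of $T_x$. So the mean of $q$ on the class equals that of $q_{x_1}$. For the same reason,
\begin{equation}\label{eq:past}
\pi_\rho(q_{x_1}|\cF_{(-\infty,x_1)})=\lim_{x\to\infty}\pi_\rho(q_x|\cF_{(-\infty,x_1)})=0\qquad\text{for all }\rho.
\end{equation}

Let $\mathsf T(\alpha,\beta)$ be the transfer matrix on words of $r+1$ letters, with weight $\alpha$ per $\mathsf M$ and $\beta$ per $\mathsf D$. Let $\sigma(\alpha,\beta)$ be its spectral radius. Summing over all words of $L$ letters with the boundary conditions of the class, we get
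\[\sum q_{x_1}\alpha^{\#\mathsf M}\beta^{\#\mathsf D}e^{-H}=\mathsf v(\alpha,\beta)\,\mathsf T(\alpha,\beta)^{L-r-1}\,\mathsf w.\]
Here $\mathsf v$ is a row of homogeneous polynomials and $\mathsf w$ is a positive vector, and both range over finite sets. Take $(\alpha,\beta)=(e^{\lambda-p},e^{\lambda-2p})$ and replace $\mathsf w$ by the Perron vector in \eqref{eq:cyl}. The sum is then proportional to \eqref{eq:past}, so it vanishes for all $L$. The ratio $\alpha/\beta=e^p$ takes all positive values. Hence $\mathsf v\mathsf P=0$ for all $\alpha,\beta>0$, where $\mathsf P$ is the Perron projection of $\mathsf T$.

We deduce that, for complex $\alpha,\beta$ with $|\alpha|+|\beta|=1$,
\begin{equation}\label{eq:complex}
|\mathsf v(\alpha,\beta)\mathsf T(\alpha,\beta)^L|\le Ce^{-L/C}\sigma(|\alpha|,|\beta|)^L.
\end{equation}
By compactness it suffices to prove this near each point. Suppose first that $\alpha$ and $\beta$ are non-zero with different arguments. Then two diagonal entries of $\mathsf T$ have different arguments, so $\sigma(\alpha,\beta)<\sigma(|\alpha|,|\beta|)$ by Wielandt's theorem, and \eqref{eq:complex} holds nearby. Otherwise we may assume $\alpha,\beta\ge0$ by homogeneity. The leading eigenvalue is then simple and strictly dominant; when $\alpha\beta=0$ this is because $\mathsf T^{r+1}$ has rank one. So $\mathsf P$ extends analytically to a complex neighborhood, where $\mathsf v\mathsf P=0$ persists, and \eqref{eq:complex} again holds.

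By Cauchy's formula, the coefficient of $\alpha^k\beta^{L-k}$ in our sum is at most
\[Ce^{-L/C}\inf_{\alpha,\beta>0}\sigma(\alpha,\beta)^L\alpha^{-k}\beta^{k-L}\]
in absolute value. The partition function of the class is $e^{o(L)}$ times the same infimum. This is the classical fact that the canonical free energy converges to the Legendre transform of the pressure \cite{Ru}. The convergence is uniform in $k$, since consecutive partition functions have ratio $\asymp(L-k)/(k+1)$. This proves \eqref{eq:expo}.

The flow $\gamma^i_b=\mathbf 1_{|b|\le i}\nabla_bS_{B_i}^{-1}q^{(i-1)}$ has divergence $q^{(i-1)}-q^{(i)}$. Therefore the flow
\[\Gamma^n_b=\omega\mathbf 1_{b=0}-\sum_{0\le i<n}(\gamma^i_b-\tau_1\gamma^i_{b-1})\]
is supported on $B_n$, has divergence $q^{(n-1)}-\tau_1q^{(n-1)}$, and satisfies $\sum_b\tau_{-b}\Gamma_b^n=\omega$. Subtracting $\mathbf 1_{|b|\le n}\nabla_bS_{B_n}^{-1}(q^{(n-1)}-\tau_1q^{(n-1)})$ turns it into a cycle $\tilde\Theta^n$. By \eqref{eq:inv} and \eqref{eq:expo}, the cycles $\Theta^1=\tilde\Theta^1$ and $\Theta^n=\tilde\Theta^n-\tilde\Theta^{n-1}$ have the required properties.
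\end{proof}

\subsection{The cell problem}\label{ssec:cell}
For a flow $v$, set $K_x^nv=\sum_bs_b\,(\tau_x\Theta^n_{b-x})\,v_b$. For any function $Y$, \eqref{eq:ibp} shows that $K_x^n\nabla Y$ has mean zero on $B_n(x)$-classes. Hence
\begin{equation}\label{eq:K}
K_x^n\nabla Y=\sum_{b\in B_n(x)}s_b\nabla_bS_{B_n(x)}^{-1}K_x^n\nabla Y.
\end{equation}
This identity will put the generator in divergence form, with the coefficient
\[(\cA_mv)_b=a_bv_b+\sum_{n\le m}\ \sum_{x\in B_n(b)}\nabla_bS_{B_n(x)}^{-1}K_x^nv.\]

The operator $\cA_m$ commutes with translations, so it acts on forms. It increases their range by at most $Cm$. By \eqref{eq:inv} and Lemma \ref{lem:cycles}, its norm is at most $C$, both for $\|\cdot\|$ and for $\|\cdot\|_\infty$. On the completed space of forms it converges to an operator $\cA$, with $\|\cA-\cA_m\|\le Ce^{-m/C}$. Moreover,
\begin{equation}\label{eq:coer}
\langle v,\cA_mv\rangle=\langle v,av\rangle=\tfrac12\pi(cv^2)\asymp\|v\|^2\qquad\text{for }v=\alpha e+dF.
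\end{equation}
To see this, write $v_b=\nabla_bY$ on $B_n$. By translation invariance and \eqref{eq:K}, the $n$-th term of $\cA_m$ contributes
\[-\pi(YK_0^n\nabla Y)=-\tfrac12\pi\big(K_0^n\nabla(Y^2)\big)+\tfrac12\sum_b\pi\big(s_b\Theta_b^n(\nabla_bY)^2\big)=0.\]

By the Lax--Milgram lemma, there is a unique $v^\rho$ in the closure of $\{e+dF\}$ such that $\cA v^\rho$ is orthogonal to every $dF$. We define
\begin{equation}\label{eq:Phi}
\hat a(\rho)=\frac{\langle e,\cA v^\rho\rangle}{\|e\|^2},\qquad\Phi(\rho)=\int_{1/2}^{\max(\rho,1/2)}\hat a(\varrho)z'(\varrho)\,d\varrho.
\end{equation}
We have $\|v^\rho\|\ge\|e\|$ and $\|v^\rho\|^2\asymp\langle v^\rho,\cA v^\rho\rangle=\langle e,\cA v^\rho\rangle\le C\|e\|\|v^\rho\|$. So $\hat a\asymp1$ and $\Phi\asymp z\asymp(2\rho-1)^+$. By Lemma \ref{lem:gibbs}, $\|e\|^2=\chi z'$, whence $\hat az'=\pi(c(v^\rho)^2)/(2\chi)$. In the reversible case $\omega=0$ and $\cA=a$. Then $v^\rho$ minimizes $\pi(cv^2)$, which gives \eqref{eq:GK}. The continuity of $\hat a$ is part of the next statement.

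\begin{proposition}[Correctors]\label{prop:corr}
Let $\rho\in I_\eps$ and $m=\lceil1/\eps\rceil$. There are a local function $F$ and a cycle $\Psi$, with ranges and supremum norms at most $\exp(C|\log\eps|^3)$, such that the form
\[w=\cA_m(e+dF)-\hat a(\rho)e-[\Psi]\]
satisfies $\pi_{\rho'}(w^2)\le C\eps^2$ whenever $|\rho'-\rho|\le\exp(-C|\log\eps|^3)$. For these $\rho'$ we also have $|\hat a(\rho')-\hat a(\rho)|\le C\eps$.
\end{proposition}

We deduce it from the following lemma.

\begin{lemma}\label{lem:step}
There is a constant $C_0\ge1$ with the following property. Let $\rho\in I_\eps$, and let $v$ be a form of range $R\ge r+2$. There are a number $\alpha$, a function $F$ and a cycle $\Psi$, of range $\eps^{-C}R$ and bounded by $(R/\eps)^C\|v\|_\infty$, such that $w=\alpha e+dF+[\Psi]$ satisfies
\[\|w\|\le C_0\|v\|,\qquad\langle v,w\rangle\ge\tfrac14\|v\|^2.\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:corr}]
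By \eqref{eq:coer}, there are constants $h,\theta\in(0,\frac13)$ such that $\|(1-h\cA_m)dF\|\le(1-3\theta)\|dF\|$ for all $F$.

In Lemma \ref{lem:step} we have $\|v-w/(4C_0^2)\|^2\le(1-1/(16C_0^2))\|v\|^2$. A bounded number of applications therefore decomposes any form as
\begin{equation}\label{eq:hodge}
v=\alpha e+dF+[\Psi]+v',\qquad\|v'\|\le\theta\|v\|.
\end{equation}
By orthogonality, $\|dF\|\le(1+\theta)\|v\|$.

We construct forms $v^n=\cA_m(e+dF^n)-\alpha^ne-[\Psi^n]$, starting from $(F^0,\alpha^0,\Psi^0)=(0,0,0)$. At each step we decompose $v^n$ as in \eqref{eq:hodge} and add $(-hF,\alpha,\Psi)$ to the triple. Then $v^{n+1}=(1-h\cA_m)dF+v'$, so $\|v^{n+1}\|\le(1-\theta)\|v^n\|$. For some $n\le C|\log\eps|$ we reach
\begin{equation}\label{eq:res}
\|v^n\|\le C\eps\|e\|,\qquad\|dF^n\|\le C\|e\|.
\end{equation}
Each step multiplies ranges by at most $\eps^{-C}$, so they stay below $\exp(C|\log\eps|^2)$. Each step then multiplies supremum norms by at most $\exp(C|\log\eps|^2)$. This gives the stated sizes for $F=F^n$ and $\Psi=\Psi^n$.

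By Lemma \ref{lem:gibbs}(a), $\pi_{\rho'}$ and $\pi_\rho$ agree up to a factor $2$ on all the sites involved. So \eqref{eq:res} also holds at density $\rho'$, at which we now work. The element $\tilde v=\cA(e+dF)-\alpha^ne-[\Psi]$ has norm at most $C\eps\|e\|$. With $y=e+dF-v^{\rho'}$, orthogonality gives $\langle y,\cA y\rangle=\langle y,\tilde v\rangle$, so $\|y\|\le C\eps\|e\|$. Pairing $\tilde v$ with $e$ now gives $|\alpha^n-\hat a(\rho')|\le C\eps$. This includes the case $\rho'=\rho$, and both claims follow.
\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}
Steps 1 and 2 follow the scheme of Varadhan's characterization of closed forms \cite{Va,KL}. Step 3 is a quantitative form of the Hewitt--Savage argument. Normalize $\|v\|=1$. Let $K$ be a large integer, to be chosen of size $\eps^{-C}$, and let $L=K^3R$.

\medskip
\textsc{Step 1 -- Decomposition in a box.} Let $\Lambda=B_{3L}$ and $V=S_\Lambda^{-1}\sum_{b\in\Lambda}s_bv_b$. Then $\Psi_b=\mathbf 1_{b\in\Lambda}(v_b-\nabla_bV)$ is a cycle, and it is orthogonal to $(\nabla_bV)$ by \eqref{eq:ibp}. Set $\vartheta^2=|\Lambda|^{-1}\sum_b\|\tau_{-b}\Psi_b\|^2\le1$. Using \eqref{eq:gap} for the last bound, we get
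\begin{equation}\label{eq:box}
\frac{\langle v,[\Psi]\rangle}{|\Lambda|}=\vartheta^2,\quad\frac{\|[\Psi]\|}{|\Lambda|}\le1,\quad\sum_{b\in\Lambda}\|\nabla_bV\|_2^2\le CL,\quad\|V\|_2^2\le CL^3.
\end{equation}

\textsc{Step 2 -- Averaging the potential.} Let $M_n=\pi(V|\cF_{B_n})$ and $\Delta_n=M_n-M_{n-1}$. Call a bond $b$ \emph{interior to $B_n$} if $-n+r\le b\le n-r-1$. For such a bond, the Markov property gives
\begin{equation}\label{eq:comm}
\nabla_bM_n=\pi(\nabla_bV|\cF_{B_n}).
\end{equation}
Define $\kappa\asymp L^{-2}$ by $\kappa\sum_{n=L}^{2L}2(n-r)=1$, and set
\[F=\kappa\sum_{n=L}^{2L}M_n,\qquad\delta=\kappa\sum_{n=L}^{2L}\tau_{-n}\Delta_n.\]
The function $\delta$ depends only on sites $x\le0$. The $\Delta_n$ are orthogonal, so $\|\delta\|_2\le\kappa\sqrt{L+1}\,\|V\|_2\le C$.

Split $dF=\kappa\sum_n\sum_b\tau_{-b}\nabla_bM_n$ as $D^0+D^++D^-$, according to whether $b$ is interior to $B_n$, to the right of the interior bonds, or to their left. In $D^0$ we use \eqref{eq:comm} and $\nabla_bV=v_b-\Psi_b$. Since $v_b$ is $\cF_{B_n}$-measurable for $|b|\le n-R$,
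\begin{equation}\label{eq:bulk}
\|D^0\|\le C,\qquad\langle v,D^0\rangle\ge1-CR/L-C_1\vartheta
\end{equation}
for some constant $C_1$.

Next, $\nabla_{n-j}M_{n-j-1}=0$ and $\kappa\|\Delta_n\|_2\le CL^{-1/2}$. So for $0\le j\le r+1$ we have, in $L^2$,
\[\kappa\sum_{n=L}^{2L}\tau_{j-n}\nabla_{n-j}M_n=\nabla_0\sum_{i=0}^j\tau_i\delta+O(L^{-1/2}).\]
Summing over $j\le r$ gives $D^+$. For $j=r+1$ the bond is interior, so the left-hand side is $O(1/L)$ by \eqref{eq:box} and \eqref{eq:comm}. Thus
\begin{equation}\label{eq:bdry}
D^+=\nabla_0\sum_{i=0}^{r+1}(r+1-i)\tau_i\delta+O(L^{-1/2}),\qquad\nabla_0\sum_{i=0}^{r+1}\tau_i\delta=O(L^{-1/2}).
\end{equation}
In particular $\|D^+\|\le C$.

\medskip
\textsc{Step 3 -- The boundary term is almost local.} Let $X_j$ be the restriction of $\xi$ to $[-j-r,-j]$, and let $\delta^\circ=\pi(\delta|X_0)$. We claim that
\begin{equation}\label{eq:local}
|\pi(G(\delta-\delta^\circ))|\le\eps^{-C}K^{-1/2}\|G\|_2\qquad\text{for $\cF_{[-2R,\infty)}$-measurable }G.
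\end{equation}
Replacing $G$ by $\pi(G|\cF_{(-\infty,0]})-\pi(G|X_0)$, we may assume that $G$ is $\cF_{[-2R,0]}$-measurable and $\pi(G|X_0)=0$. We must then bound $\pi(G\delta)$.

For $r+2\le j\le L$ and $n\ge L$, the bond $b=n-j$ is interior to $B_{n-1}$ and $B_n$. By \eqref{eq:comm}, $\nabla_b\Delta_n$ is the $n$-th martingale increment of $\nabla_bV$. By Cauchy--Schwarz and the orthogonality of these increments,
\[\sum_{j=r+2}^L\|\nabla_{-j}\delta\|_2^2\le\kappa^2(L+1)\sum_{b\in\Lambda}\|\nabla_bV\|_2^2\le CL^{-2}.\]
Let $\delta'$ be the average of $\delta$ over the classes of the bonds $-K^2R,\dots,-r-2$. By \eqref{eq:gap}, $\|\delta-\delta'\|_2\le CK^2R/L=C/K$.

Given $X_0$, the successive excursions of the Markov chain $(X_j)_{j\ge0}$ away from the state $X_0$ are independent and identically distributed. The function $G$ depends only on the first $2R$ of them. Let $\mathcal B$ be the event that the first $2KR$ excursions have total length at most $K^2R-r$. On $\mathcal B$, permuting these excursions only rearranges the particles of $[-K^2R,-r-1]$. So $\delta'\mathbf 1_{\mathcal B}$ is invariant under such permutations.

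In $\pi(G\delta'\mathbf 1_{\mathcal B})$ we may therefore replace $G$ by the average of $K$ copies of it which, given $X_0$, are independent and centered. This gives $|\pi(G\delta'\mathbf 1_{\mathcal B})|\le CK^{-1/2}\|G\|_2$. By Lemma \ref{lem:gibbs}(a), all mean hitting times of the chain are at most $\eps^{-C}$. Hence $\pi(\mathcal B^c|\cF_{[-2R,0]})\le\eps^{-C}/K$ by Markov's inequality, and $\|G\mathbf 1_{\mathcal B^c}\|_2\le\eps^{-C}K^{-1/2}\|G\|_2$. This proves \eqref{eq:local}.

\medskip
\textsc{Step 4 -- Identification of the boundary term.} By \eqref{eq:ibp} and \eqref{eq:local}, every form $y$ of range $R$ satisfies
\begin{equation}\label{eq:test}
|\langle y,\nabla_0\tau_i(\delta-\delta^\circ)\rangle|\le\eps^{-C}K^{-1/2}\|y\|,\qquad0\le i\le r+1.
\end{equation}
Take $y=d\delta^\circ=\nabla_0\sum_{i=0}^{r+1}\tau_i\delta^\circ$. With the second part of \eqref{eq:bdry}, this gives $\|d\delta^\circ\|\le\eps^{-C}K^{-1/2}$. By Lemma \ref{lem:gibbs}(a), a bound of the same form holds for $\|d\delta^\circ\|_\infty$.

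The map $d$ is linear on the finite-dimensional space of functions of $X_0$, and does not depend on $\rho$. A fixed projection onto its kernel therefore sends $\delta^\circ$ to a function $\delta^*$ with
\[d\delta^*=0,\qquad\|\delta^\circ-\delta^*\|_\infty\le\eps^{-C}K^{-1/2}.\]

Let $\beta_0$ be the value of $\delta^*$ on the full configuration. On configurations with finitely many holes, $\sum_x(\delta^*_x-\beta_0)$ is invariant under moves, so it depends only on the number of holes. Spreading the holes far apart shows that it equals this number times a constant $\beta$. By Lemma \ref{lem:tele},
\[\delta^*=\beta_0+\beta(1-\xi_0)+F^+-\tau_1F^+,\]
where $F^+$ has range $r$ and $|\beta|+\|F^+\|_\infty\le C\|\delta\|_\infty$. Consequently
\[w^+:=\nabla_0\sum_{i=0}^{r+1}(r+1-i)\tau_i\delta^*=-\sum_{i\in\Z}i\,\nabla_0\tau_i\delta^*=\beta e-dF^+.\]

We now take $K=\lceil\eps^{-C}\rceil$ with $C$ large. By \eqref{eq:bdry} and \eqref{eq:test}, $|\langle y,D^+-w^+\rangle|\le\frac18\|y\|$ for every form $y$ of range $R$. The choice $y=w^+$ gives $\|w^+\|\le C$, with $C$ independent of $\eps$. The mirror argument gives a form $w^-$ of the same type for $D^-$.

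\medskip
\textsc{Step 5 -- Conclusion.} Let $w=dF-w^+-w^-+C_1^2[\Psi]/|\Lambda|$. Then $\|w\|\le C$, and by \eqref{eq:box} and \eqref{eq:bulk},
\[\langle v,w\rangle\ge\tfrac12-C_1\vartheta+C_1^2\vartheta^2\ge\tfrac14.\]
The functions $F$, $F^\pm$ and $\Psi_b$ have range $CL$. By \eqref{eq:inv}, they and the coefficient of $e$ are bounded by $CL^4\|v\|_\infty$.\qed

\section{Proof of the Replacement Lemma \ref{lem:RL}}\label{sec:repl}

\subsection{The corrected functional}
We return to the scales \eqref{eq:scales} and set $m=\lceil1/\eps\rceil$. Choose equally spaced densities $\frac12+\eps=\varrho_0<\dots<\varrho_k=1-\eps$, with $k=N^{o(1)}$ and with a mesh below the distance allowed in Proposition \ref{prop:corr}. Let $(\zeta_i)$ be the piecewise linear partition of unity on $[0,1]$ with $\zeta_i(\varrho_j)=\mathbf 1_{i=j}$, $\zeta_0=1$ on $[0,\varrho_0]$ and $\zeta_k=1$ on $[\varrho_k,1]$.

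For $0<i<k$, let $F^i,\Psi^i$ be given by Proposition \ref{prop:corr} at density $\varrho_i$. For $i=0,k$ take them to be zero. In all cases set
\[w^i=\cA_m(e+dF^i)-\hat a(\varrho_i)e-[\Psi^i].\]
Since $|w^0|,|w^k|\le Cs$ and $\pi_\varrho(s)=2(1-\varrho)z(\varrho)$, we have
\begin{equation}\label{eq:small}
\sum_i\zeta_i(\varrho)\,\pi_\varrho\big((w^i)^2\big)\le C\eps\qquad\text{for all }\varrho\in(\tfrac12,1).
\end{equation}
Local functions defined on $\cE$ are extended by zero to words with a defect. Let $R=N^{o(1)}$ be larger than ten times all the ranges above, including those of $\Theta^1,\dots,\Theta^m$.

Define $\Xi$ by $\Xi(0)=0$ and $\Xi'(z(\varrho))=\sum_i\zeta_i(\varrho)\hat a(\varrho_i)$, with $\Xi'$ constant on $[1,\infty)$. Then $\Xi'$ is bounded and $N^{o(1)}$-Lipschitz. On $I_\eps$ we have $|\Xi'\circ z-\hat a|\le C\eps$, and $z$ varies by at most $C\eps$ outside $I_\eps$. So $|\Xi\circ z-\Phi|\le C\eps$.

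Finally, set
\[W_x^i=\bar\varphi_x\,\zeta_i(\bar\eta_x),\qquad Z=\sum_{x,i}W_x^i\,\tau_xF^i,\qquad Y=N^2Q+Z.\]
By \eqref{eq:phi}, $N^{-2}(|Z|+|\partial_tZ|)\le N^{o(1)}/\ell$. By Dynkin's formula for $N^{-2}Y$ and a summation by parts, it suffices to prove that
\begin{equation}\label{eq:goal}
\Big|\E\int_0^t\Big(\cL_NY-\sum_x\varphi_x\big(\Xi(\bar g_x)-\Xi(\bar g_{x+1})\big)\Big)\Big|\le C\sqrt{\eps\log N}.
\end{equation}

\subsection{Reduction to a divergence}
Call a bond $b$ \emph{regular} if $B_{2R}(b)$ contains no defect, a property invariant under $T_b$. We write $\sum'$ for sums over regular bonds. At most $\cM_{2R}$ other bonds have $s_b\ne0$. We need three identities.

\medskip
\textsc{The generator.} An exchange changes $Y$ by at most $N^{o(1)}$. On a regular bond, Lemma \ref{lem:cycles} gives
\[c_b=s_b\Big(a_b+\sum_{n\le m}\sum_x\tau_x\Theta^n_{b-x}\Big)+O(e^{-m/C}).\]
Apply \eqref{eq:K} at each $x$ such that $B_R(x)$ has no defect, and bound the terms carried by non-regular bonds separately. Since $m/\log N\to\infty$, we obtain
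\begin{equation}\label{eq:one}
\cL_NY={\sum_b}'s_b\,v_b^{(1)}+O\big(N^{o(1)}\cM_{2R}+1/N\big),\qquad v^{(1)}_b=(\cA_m\nabla Y)_b.
\end{equation}

\textsc{The cycles.} At the same sites $x$, the translate of $\Psi^i$ by $x$ has zero divergence. Multiplying by $W_x^i$ and summing, we get
\begin{equation}\label{eq:two}
{\sum_b}'s_b\,v_b^{(2)}=O\big(N^{o(1)}\cM_{2R}\big),\qquad v_b^{(2)}=\sum_{x,i}W_x^i\,\tau_x\Psi^i_{b-x}.
\end{equation}

\textsc{The chain rule.} For $x-\ell\le y\le x+\ell+1$, delete the site $y$ from the word $\eta_{x-\ell}\cdots\eta_{x+\ell+1}$. Sum $g$ over the positions of the new word at distance at least $r$ from its ends, and divide by $2\ell+1$. The result is $\bar g_x+O(1/\ell)$. Let $\alpha_{x,y}$ be the value of $\Xi'$ at this point. By Taylor's formula,
\[\Xi(\bar g_x)-\Xi(\bar g_{x+1})=\frac{g_{x-\ell}\,\alpha_{x,x-\ell}-g_{x+\ell+1}\,\alpha_{x,x+\ell+1}}{2\ell+1}+O(N^{o(1)}\ell^{-2}).\]

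The numerator is the sum over $b\in B_\ell(x)$ of $g_b\alpha_{x,b}-g_{b+1}\alpha_{x,b+1}$. This term vanishes if $\eta_b=\eta_{b+1}$. Otherwise it equals $s_b(\eta_b-\eta_{b+1})\alpha^*_{x,b}$, where $\alpha^*_{x,b}$ is $\alpha_{x,y}$ for the occupied site $y$ of the bond. The deleted word is the same before and after the exchange at $b$, so $\alpha^*_{x,b}$ is exactly invariant under $T_b$. Hence
\begin{equation}\label{eq:three}
\begin{gathered}
\sum_x\varphi_x\big(\Xi(\bar g_x)-\Xi(\bar g_{x+1})\big)={\sum_b}'s_b\,v_b^{(3)}+O\big(\cM_{2R}+N^{o(1)}N\ell^{-2}\big),\\
v_b^{(3)}=\frac{e_b}{2\ell+1}\sum_{x\in B_\ell(b)}\varphi_x\,\alpha^*_{x,b}.
\end{gathered}
\end{equation}

By Lemma \ref{lem:dir}, the errors in \eqref{eq:one}--\eqref{eq:three} contribute at most $N^{o(1)}N^{-1/5}$ to \eqref{eq:goal}.

Let $v_b=v_b^{(1)}-v_b^{(2)}-v_b^{(3)}$ on regular bonds, and $v_b=0$ elsewhere. The move $T_b$ does not change $\bar\eta_x$ when $|x-b|\le R$. So $v_b$ fails to be odd at $b$ only through the dependence of $\varphi$ on $\eta$. By \eqref{eq:jump}, $|v_b+v_b\circ T_b|\le N^{o(1)}/(N\ell)$. To the odd part of $v_b$ we apply \eqref{eq:ibp} with $G=f_t$, and write $\nabla_bf=(\sqrt f+\sqrt f\circ T_b)\nabla_b\sqrt f$. Cauchy--Schwarz and Lemma \ref{lem:dir} then give
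\begin{equation}\label{eq:CS}
\Big|\E\int_0^t\sum_bs_bv_b\Big|\le C\sqrt{\log N}\,\Big(\E\int_0^t\frac1N\sum_bv_b^2\Big)^{1/2}+\frac{N^{o(1)}}\ell.
\end{equation}

\subsection{Estimate of the flow}
By \eqref{eq:phi} and \eqref{eq:jump}, both $|W^i_{x+1}-W^i_x|$ and $\sum_x|\nabla_bW_x^i|$ are at most $N^{o(1)}/\ell$. Hence, when $B_R(b)$ has no defect,
\[\nabla_bY=\sum_iW_b^i\,\tau_b(e+dF^i)+O(N^{o(1)}/\ell).\]
The value $(\cA_m\nabla Y)_b(\eta)$ is a linear combination, with coefficients of total mass at most $C$, of values $\nabla_{b'}Y(\eta')$. Here $|b'-b|\le2m$, and $\eta'$ is obtained from $\eta$ by at most $Cm^2$ moves near $b$. For these, $W^i_{b'}(\eta')=W^i_b(\eta)+O(N^{o(1)}/\ell)$. We may thus freeze the weights in $v^{(1)}$, and likewise in $v^{(2)}$. On regular bonds this gives
\[v_b=\bar\varphi_b\sum_i\zeta_i(\bar\eta_b)\,\tau_bw^i+\frac{e_b}{2\ell+1}\sum_{x\in B_\ell(b)}\varphi_x\big[\Xi'(z(\bar\eta_b))-\Xi'(\bar g_x)\big]+O\Big(\frac{N^{o(1)}}\ell\Big).\]

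We use Lemma \ref{lem:one} with $\mathcal G=\{\xi_0,g\}\cup\{(w^i)^2:0\le i\le k\}$, and bound the average of $v_b^2$ over $b\in B_\ell(y)$ according to the type of $y$.
\begin{itemize}
\item If $y$ is quiet, only $i=0$ or $i=k$ occurs. So $|v_b|\le Cs_b+N^{o(1)}/\ell$, and the average is at most $C\eps$ by \eqref{eq:good}.
\item If $y$ is typical with density $\varrho$, then $v_b=\bar\varphi_b\sum_i\zeta_i(\varrho)\tau_bw^i+O(N^{o(1)}\ell^{-1/8})$. By convexity and \eqref{eq:small}, the average is at most $C\eps$.
\item If $y$ is bad, the average is at most $N^{o(1)}$.
\end{itemize}
Averaging over $y$, we find that $\E\int_0^t\frac1N\sum_bv_b^2\le C\eps$. Inserting this in \eqref{eq:CS} proves \eqref{eq:goal}, and with it Lemma \ref{lem:RL}.\qed

\end{document}
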